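# The dimension of harmonic measure for arbitrary actions on hyperbolic spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the harmonic measure of a random walk on a Gromov hyperbolic space is exact dimensional, with dimension equal to Furstenberg entropy over drift. No properness, discreteness, acylindricity, growth or bounded geometry assumption is made. Either the entropy or the drift may be infinite. When both are infinite, exact dimensionality can fail, even on a free group. In the same generality we prove a Ledrappier–Young formula for any finite product of hyperbolic spaces. Finally, for hyperbolic groups and under a first moment condition alone, we show that the harmonic measure has maximal dimension exactly when it is absolutely continuous. This answers two questions of Tanaka.

## 1. Introduction

### Setting

Let $(X,d)$ be a separable Gromov hyperbolic metric space with base point $o$. It need not be proper or geodesic. Balls $B(z,r)$ and dimensions in $\partial X$ refer to the gauge $e^{-(z|z')}$, as in [T19]; see §2.

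Let $G$ be a Polish group acting continuously on $X$ by isometries, and write $|g|=d(o,go)$. This includes every isometric action of a countable group, since one may replace $X$ by an orbit.

Let $\mu$ be a Borel probability measure on $G$. Let $x_1,x_2,\dots$ be the coordinates on $(\Omega,\mathbb P)=(G^{\mathbb N},\mu^{\otimes\mathbb N})$, let $T$ be the shift, and put $w_n=x_1\cdots x_n$. The *drift* is $\ell=\lim \mathbb E|w_n|/n$ if $\mathbb E|x_1|<\infty$, and $\ell=\infty$ otherwise. We call the walk **ballistic** on $X$ if at least one of the following holds:

* **(a)** $0<\ell<\infty$.
* **(b)** $\mu$ is carried by a countable set and is *non-elementary*: the semigroup generated by its atoms contains two loxodromic isometries with disjoint pairs of fixed points.

In both cases $\ell>0$, and $w_no$ converges almost surely to a point $\xi\in\partial X$ (Lemma 1). The law $\nu$ of $\xi$ is the *harmonic measure*. Its *Furstenberg entropy* is
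$$h=\int \mathrm{KL}(g\nu\,\|\,\nu)\,d\mu(g)=I(x_1;\xi)\in[0,\infty],$$
where $\mathrm{KL}$ is relative entropy and $I$ is mutual information.

If $G$ is countable and the Shannon entropy $H(\mu)$ is finite, then $h\le h_{\rm RW}:=\lim H(\mu^{*n})/n$. Equality holds if and only if $(\partial X,\nu)$ is the Poisson boundary [KV, K00].

### Previous results

The formula $\dim\nu=h_{\rm RW}/\ell$ was proved for free groups and trees by Ledrappier [L01] and Kaimanovich [K98]. Le Prince [LP] proved the upper bound for discrete actions. Blachère, Haïssinsky and Mathieu [BHM] proved the formula for symmetric finitely supported walks on hyperbolic groups.

Tanaka [T19] proved exact dimensionality and the formula for non-elementary walks of finite first moment on countable groups, with $X$ geodesic, in three cases:

1. $X$ is proper, $\#\{g:|g|\le r\}\le Ce^{Cr}$, and the semigroup generated by the support of $\mu$ is a group.
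2. $X$ is proper with bounded growth at some scale, and $\#\{g:|g|\le r\}\le Ce^{Cr}$.
3. The action is acylindrical, $H(\mu)<\infty$, and the semigroup generated by the support is a group.

He asked what happens without the growth condition [T19, Question 4.3], and suggested that $h$ should replace $h_{\rm RW}$. Dussaule and Yang [DY] later treated boundaries of relatively hyperbolic groups.

For non-discrete groups, strong results are known for stationary measures on finite-dimensional manifolds. See Hochman–Solomyak [HS], Rapaport [Ra] and Ledrappier–Lessa [LL] for linear groups. For diffeomorphisms, see the recent work of He–Jiao–Xu [HJX], Mukherjee [Mu], Brown–Rodriguez Hertz [BRH] and Brown–Lee [BL]. These results overlap with ours for spaces such as $\mathbb H^n$, but do not apply to general Gromov boundaries.

For products, Tanaka [T24] treated two proper spaces with bounded growth at some scale, a countable group of at most exponential orbit growth, and finite first moment. Possible extensions to more factors are discussed there in a remark.

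For hyperbolic groups, maximal dimension is known to be equivalent to absolute continuity when $\mu$ is generating and has finite support or superexponential moments [BHM, GMM]. The proofs use Ancona's inequalities. Tanaka asked whether a first moment suffices [T19, Question 4.1].

### New results

**Theorem A.** *Suppose that the walk is ballistic and that $h$ and $\ell$ are not both infinite. Then for $\nu$-almost every $z$,*
$$\lim_{r\to0}\frac{\log\nu(B(z,r))}{\log r}=\frac h\ell\in[0,\infty].$$
*In particular, $\dim\nu=h/\ell$.*

This answers [T19, Question 4.3] and the question about semigroups in [T19, Remark 3.4]. It contains the three cases above, in each of which $\partial X$ is the Poisson boundary. It also applies to arbitrary non-elementary actions of countable groups on $\mathbb R$-trees, locally infinite hyperbolic graphs and infinite-dimensional hyperbolic space.

For an explicit application, suppose that a countable group acts non-elementarily on a geodesic hyperbolic space with a WPD element. Suppose also that $\mu$ has finite entropy and generates the group as a semigroup. Then $(\partial X,\nu)$ is the Poisson boundary [CFFT, Theorem 1.2]. So **$\nu$ is exact dimensional of dimension $h_{\rm RW}/\ell$, with no moment assumption**. An example is $\mathrm{Out}(F_n)$, $n\ge3$, acting on the free factor complex.

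Theorem A is a special case of a result on products and conditional measures. A *boundary variable* is a Borel map $\eta$ from $\Omega$ to a standard Borel $G$-space such that $\eta=x_1\cdot(\eta\circ T)$ almost surely. Examples are the map to a point, the limit point in any ballistic action, and any tuple of boundary variables.

**Theorem B.** *Let $G$ act as above on $X_1,\dots,X_k$. Suppose that the walk is ballistic on each $X_i$, with drift $\ell_i$ and limit point $\xi^i$. Let $\eta$ be a boundary variable, and let $\nu^\eta$ be the conditional law of $(\xi^1,\dots,\xi^k)$ given $\eta$. For $S\subset[k]=\{1,\dots,k\}$ put*
$$\xi^S=(\xi^i)_{i\in S},\qquad h(S)=I(x_1;\xi^S\mid\eta).$$
*Assume that all $\ell_i$ are finite, or that $h([k])<\infty$. Then for any $a_1,\dots,a_k>0$, almost surely,*
$$\lim_{t\to\infty}-\frac1t\log\nu^\eta\Big(\prod_{i=1}^kB(\xi^i,e^{-a_it})\Big)=\int_0^\infty h\big(\{i:a_i/\ell_i>s\}\big)\,ds.\tag{1}$$
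*In particular, if $\ell_1\ge\dots\ge\ell_k$, then $\nu^\eta$ is almost surely exact dimensional for the maximum of the gauges, and*
$$\dim\nu^\eta=\sum_{i=1}^k\frac{I(x_1;\xi^i\mid\eta,\xi^{i+1},\dots,\xi^k)}{\ell_i}.$$

The case $h=\ell=\infty$ must be excluded from Theorem A.

**Theorem C.** *There is a symmetric, fully supported probability measure on the free group $F_2$ whose harmonic measure satisfies, almost everywhere,*
$$\liminf_{r\to0}\frac{\log\nu(B(z,r))}{\log r}=0,\qquad \limsup_{r\to0}\frac{\log\nu(B(z,r))}{\log r}=\log3=\dim\partial F_2 .$$

Our last result answers [T19, Question 4.1].

**Theorem D.** *Let $\Gamma$ be a group of isometries acting properly and cocompactly on a proper geodesic hyperbolic space $X$, for example a hyperbolic group acting on a Cayley graph. Let $\mu$ be a non-elementary probability measure on $\Gamma$ with finite first moment. Let $v=\dim\partial X$, and let $\lambda$ be the $v$-dimensional Hausdorff measure on $\partial X$. Then exactly one of the following holds:*

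1. *$\nu\ll\lambda$ and $\dim\nu=h/\ell=v$;*
2. *$\nu\perp\lambda$ and $\dim\nu=h/\ell<v$.*

*In the first case, if the semigroup generated by the support of $\mu$ is a group, then $\nu$ and $\lambda$ are equivalent.*

### Method

We telescope measures of balls along an orbit, following Ledrappier–Young [LY], Feng–Hu [FH] and Hochman–Solomyak [HS]. That method normally uses Besicovitch's differentiation theorem, which fails in general metric spaces. We observe that a one-sided substitute, valid in every Polish metric space, is enough. It costs a factor $5$ in the radius at each step, and this cost becomes negligible when the walk is read in long blocks.

For products we order the coordinates by contraction rate, as in [LY, FH, T24]. An elementary averaging inequality then replaces all further density theorems. The proof of Theorem D is in the spirit of Bowen's proof of uniqueness of the measure of maximal entropy [Bo].

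## 2. Geometric input

Write $(\cdot|\cdot)$ for the Gromov product based at $o$. Extend it to $X\cup\partial X$ by taking the infimum of lower limits along representing sequences. Then
$$(z|z'')\ge\min\{(z|z'),(z'|z'')\}-\delta .$$
For small $\varepsilon>0$ there is a symmetric function $\rho$ on $(X\cup\partial X)^2$ that satisfies the triangle inequality and
$$C^{-1}e^{-\varepsilon(z|z')}\le\rho(z,z')\le e^{-\varepsilon(z|z')},$$
with $C\ge1$. Its restriction to $\partial X$ is a complete separable metric [DSU, §§3.4, 3.6].

We set $B(z,r)=\{z'\in\partial X:\rho(z,z')<r^\varepsilon\}$. Other usual conventions change radii by bounded factors, which does not affect our statements.

Multiplying the metric of $X_i$ by a constant multiplies both $\ell_i$ and the exponent $a_i$ describing a given ball by that constant. So **we may and do assume $\varepsilon=1$**. Since $(gz|gz')\ge(z|z')-|g|$, we have
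$$\rho(g^{\pm1}z,g^{\pm1}z')\le Ce^{|g|}\rho(z,z').\tag{2}$$

**Lemma 1.** *If the walk is ballistic, then $\ell>0$ and $w_no$ converges almost surely to some $\xi\in\partial X$. For every $0<\ell'<\ell$, almost surely $\rho(w_no,\xi)\le e^{-\ell'n}$ for all large $n$.*

*Proof.* In case (b), Gouëzel [Go, Theorems 1.1 and 1.3] proves positivity of $\ell$ and convergence. He also proves that for each $\ell'<\ell$ there is $c>0$ with $\mathbb P((w_no|\xi)\le\ell'n)\le e^{-cn}$, including when $\ell=\infty$. Apply Borel–Cantelli.

In case (a), almost surely $|w_n|/n\to\ell$ by Kingman's theorem, and $|x_n|/n\to0$. Hence $(w_no|w_{n+1}o)/n\to\ell$. For $\ell'<\ell''<\ell$ we get $\rho(w_no,w_{n+1}o)\le e^{-\ell''n}$ eventually. Summing with the triangle inequality gives convergence and the stated bound. ∎

The limit $\xi$ is a boundary variable. Inequality (2) and Lemma 1 are the only geometric facts used for Theorems A and B.

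## 3. Three lemmas on metric measure spaces

In this section all spaces are complete separable metric spaces, and balls are open. Maximal inequalities with a dilated ball, like the one in the first lemma, are familiar from non-doubling harmonic analysis.

**Lemma 2.** *Let $\alpha,\beta$ be Borel probability measures on $Z$. For $s>0$ and $z\in\operatorname{supp}\alpha$ put*
$$f_s(z)=\inf_{0<r<s}\log\frac{\alpha(B(z,5r))}{\beta(B(z,r))},$$
*where a zero denominator gives $+\infty$. Then*
$$\int f_s^-\,d\alpha\le1\qquad\text{and}\qquad\lim_{s\downarrow0}\int f_s\,d\alpha\ge \mathrm{KL}(\alpha\|\beta).$$

*Proof.* By left continuity in $r$, the infimum may be taken over rational $r$. So $f_s$ is Borel, jointly in $(z,\alpha,\beta)$. It increases as $s\downarrow0$.

Let $c>0$ and let $E\subset\{f_s<\log c\}$ be Borel. Every $z\in E$ has a radius $r<s$ with $\alpha(B(z,5r))<c\,\beta(B(z,r))$. By the $5r$-covering lemma [He, Theorem 1.2], there is a countable disjoint family of these balls $B(z,r)$ whose fivefold dilates cover $E$. Therefore
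$$\alpha(E)\le c\,\beta(\{z:\operatorname{dist}(z,E)<s\}).\tag{3}$$
In particular $\alpha(f_s<-u)\le e^{-u}$, which proves the first assertion.

Let $\varphi$ be the density of the part of $\alpha$ that is absolutely continuous with respect to $\beta$. Set $\varphi=\infty$ on a $\beta$-null set carrying the singular part. Then $\mathrm{KL}(\alpha\|\beta)=\int\log\varphi\,d\alpha$.

We claim that $\sup_sf_s\ge\log\varphi$ holds $\alpha$-almost everywhere. Otherwise there are $0<c<c'$ and a compact set $E$ with $\alpha(E)>0$ on which $\sup_sf_s<\log c$ and $\varphi>c'$. Letting $s\to0$ in (3) gives
$$c'\beta(E)\le\alpha(E)\le c\,\beta(E).$$
This forces $\alpha(E)=0$, a contradiction. Monotone convergence finishes the proof. ∎

**Lemma 3.** *Let $D$ be a continuous pseudometric on $Z$, and let $m,m'$ be finite Borel measures. For all $u\in Z$ and $r>0$,*
$$\int_{B_D(u,r)}\frac{dm(z)}{m(B_D(z,2r))}\le1.\tag{4}$$
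*Consequently,*
$$\int\frac{m'(B_D(z,r))}{m(B_D(z,2r))}\,dm(z)\le m'(Z).\tag{5}$$

*Proof.* The denominators are positive on the support of $m$. If $z\in B_D(u,r)$, then $B_D(z,2r)\supset B_D(u,r)$. This gives (4). Integrating (4) against $dm'(u)$ gives (5). ∎

**Lemma 4.** *Let $m$ be a probability measure on $Z_1\times\dots\times Z_k$. Let $m_i^z$ be the conditional law of the $i$-th coordinate given that the later coordinates are $z^{i+1},\dots,z^k$. For all $r_1,\dots,r_k>0$,*
$$\int\frac{m\big(\prod_iB(z^i,r_i)\big)}{\prod_i m_i^z(B(z^i,2r_i))}\,dm(z)\le1 .$$

*Proof.* By Tonelli's theorem, the integral equals
$$\iint\prod_{i=1}^k\frac{\mathbf 1[z^i\in B(u^i,r_i)]}{m_i^z(B(z^i,2r_i))}\,dm(z)\,dm(u).$$
Fix $u$. The $i$-th factor depends only on $z^i,\dots,z^k$. Integrate successively in $z^1,z^2,\dots,z^k$ against $m_1^z,m_2^z,\dots,m_k^z$. By (4), each integration bounds one factor by $1$. ∎

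## 4. Entropy of boundary variables

For standard Borel random variables, $I(U;V\mid W)$ is the expected relative entropy of the law of $V$ given $(U,W)$ with respect to the law of $V$ given $W$. We use its symmetry and chain rule, which hold with values in $[0,\infty]$; see [Gr]. Densities between probability kernels are always chosen jointly measurable.

Let $\zeta,\eta$ be boundary variables. Write $\zeta_n=\zeta\circ T^n$ and $\eta_n=\eta\circ T^n$, so that $\zeta=w_n\zeta_n$ and $\eta=w_n\eta_n$. Let $\kappa^y$ be the conditional law of $\zeta$ given $\eta=y$, and put
$$\mathcal F_n=\sigma(x_1,\dots,x_n,\eta),\qquad J=I(x_1;\zeta\mid\eta).$$

Modulo null sets, $\mathcal F_n=\sigma(x_1,\dots,x_n,\eta_n)$. Moreover $(\zeta_n,\eta_n)$ is independent of $(x_1,\dots,x_n)$. Hence the conditional law of $\zeta$ given $\mathcal F_n$ is
$$\kappa_n=w_n\kappa^{\eta_n}.\tag{6}$$

The triple $(\kappa_n,\kappa_{n+1},\zeta)$ is the image under $w_n$ of $(\kappa_0,\kappa_1,\zeta)\circ T^n$. So $\mathbb E\,\mathrm{KL}(\kappa_{n+1}\|\kappa_n)=J$ for every $n$, and the chain rule gives
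$$\mathbb E\,\mathrm{KL}(\kappa_m\|\kappa_0)=I(x_1,\dots,x_m;\zeta\mid\eta)=mJ.\tag{7}$$

Suppose now that $J<\infty$. Then $\kappa_{n+1}\ll\kappa_n$ almost surely, and $\iota=\log\frac{d\kappa_1}{d\kappa_0}(\zeta)$ is integrable with mean $J$. For $p\le q$, the density $d\kappa_q/d\kappa_p$ is the product of the successive densities, $\kappa_q$-almost everywhere. Since $\zeta$ has conditional law $\kappa_q$, almost surely
$$\log\frac{d\kappa_q}{d\kappa_p}(\zeta)=\sum_{j=p}^{q-1}\iota\circ T^j.\tag{8}$$

The next proposition is the main step. It does not use hyperbolicity of the space on which $\zeta$ lives.

**Proposition 5.** *Suppose that $\zeta$ takes values in a complete separable metric space on which the action satisfies (2), and that $0<\ell<\infty$. Then almost surely*
$$\liminf_{r\to0}\frac{\log\kappa^\eta(B(\zeta,r))}{\log r}\ge\frac J\ell .$$
*The value $J=\infty$ is allowed.*

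*Proof.* Fix $m\ge1$ and $s>0$. Define
$$F_s=\inf_{0<r<s}\log\frac{\kappa_m(B(\zeta,5r))}{\kappa_0(B(\zeta,r))}.$$
Almost surely $\zeta$ lies in the supports of both measures. Given $\mathcal F_m$, both measures are fixed and $\zeta$ has law $\kappa_m$. Lemma 2, (7) and monotone convergence give
$$\mathbb EF_s^-\le1,\qquad\lim_{s\downarrow0}\mathbb EF_s\ge mJ.\tag{9}$$

Put $L=|w_m|+\log(5C)>0$. By (6) and (2), almost surely, for all $0<r<s$,
$$\kappa^\eta(B(\zeta,r))\le e^{-F_s}\,\kappa^{\eta_m}\big(w_m^{-1}B(\zeta,5r)\big)\le e^{-F_s}\,\kappa^{\eta_m}\big(B(\zeta_m,e^Lr)\big).\tag{10}$$

Let $L_n=\sum_{j<n}L\circ T^{jm}$ and $r_n=se^{-L_n}$. Starting with the radius $r_n$, apply (10) at $\omega,T^m\omega,\dots,T^{(n-1)m}\omega$. This is allowed because the radius at step $j<n$ is $se^{L_j-L_n}<s$. We obtain
$$-\log\kappa^\eta(B(\zeta,r_n))\ge\sum_{j<n}F_s\circ T^{jm}.$$

The map $T^m$ is ergodic, and Birkhoff's theorem holds for functions with integrable negative part. So the right side divided by $n$ tends to $\mathbb EF_s$, while $-\frac1n\log r_n\to\mathbb EL\in(0,\infty)$. In particular $\log r_{n+1}/\log r_n\to1$. By monotonicity in the radius,
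$$\liminf_{r\to0}\frac{\log\kappa^\eta(B(\zeta,r))}{\log r}\ge\frac{\mathbb EF_s}{\mathbb E|w_m|+\log(5C)} .$$
Let $s\to0$ along a sequence and use (9). Then let $m\to\infty$. ∎

## 5. Proof of Theorems A and B

Theorem A is Theorem B with $k=1$, $a_1=1$ and $\eta$ trivial. The statements about Hausdorff dimension follow from those about local dimension by the usual Frostman-type lemma, valid in any separable metric space (see [T19, §2.2]).

Put $b_i=a_i/\ell_i$, and reorder the factors so that $0=b_0\le b_1\le\dots\le b_k$. Let
$$S_i=\{i,\dots,k\},\qquad J_i=I(x_1;\xi^i\mid\eta,\xi^{i+1},\dots,\xi^k).$$
The chain rule gives $h(S_i)=\sum_{j\ge i}J_j$. With the convention $0\cdot\infty=0$, the right side of (1) is therefore
$$\Delta=\sum_{i=1}^k(b_i-b_{i-1})h(S_i)=\sum_{i=1}^kb_iJ_i .$$
This also shows that the last formula of Theorem B follows from (1). By monotonicity it suffices to prove (1) along integers $t$. Write $r_i=e^{-a_it}$.

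### Lower bound

Let $m_i$ be the conditional law of $\xi^i$ given the boundary variable $(\eta,\xi^{i+1},\dots,\xi^k)$. Almost surely,
$$\liminf_{t\to\infty}-\frac1t\log m_i(B(\xi^i,2r_i))\ge b_iJ_i .$$
This is Proposition 5 if $\ell_i<\infty$, and it is trivial if $\ell_i=\infty$.

Apply Lemma 4 to $\nu^\eta$, conditionally on $\eta$. By Markov's inequality and Borel–Cantelli, almost surely for all large $t$,
$$\nu^\eta\Big(\prod_iB(\xi^i,r_i)\Big)\le t^2\prod_im_i(B(\xi^i,2r_i)).$$
So the lower limit in (1) is at least $\Delta$.

### Upper bound

If $h([k])=\infty$, then all $b_i$ are positive by hypothesis. Thus $\Delta=\infty$ and we are done. Assume that $h([k])<\infty$, so that every $h(S)$ is finite.

Fix $\theta>0$. Put $n_0=0$ and $n_i=\lceil(b_i+\theta)t\rceil$ for $i\ge1$. Let $\kappa^i_n$ be the conditional law of $\xi^{S_i}$ given $\mathcal F_n=\sigma(x_1,\dots,x_n,\eta)$. Define
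$$M_i(n,c)=\kappa_n^i\Big(\prod_{j\ge i}B(\xi^j,cr_j)\Big),\qquad M_{k+1}(n,c)=1,$$
$$\Lambda_i=\exp\big((n_i-n_{i-1})h(S_i)+\theta t\big).$$

**Claim.** *For each $i\in[k]$ and each fixed $c\ge1$, almost surely for all large $t$,*
$$M_{i+1}(n_i,c)\le t^2\Lambda_i\,M_i(n_{i-1},2c).\tag{11}$$

*Proof.* Write $p=n_{i-1}$, $q=n_i$ and $\zeta=\xi^{S_i}$. In $\prod_{j\ge i}\partial X_j$ consider the random set
$$A=\Big\{z:\ \rho_i(z^i,w_qo_i)<r_i/2,\quad \frac{d\kappa^i_q}{d\kappa^i_p}(z)\le\Lambda_i\Big\}.$$
It is determined by $\mathcal F_q$.

Almost surely $\zeta\in A$ for all large $t$. The first condition follows from Lemma 1, since $(b_i+\theta)\ell_i>a_i$. The second follows from (8) and Birkhoff's theorem: as $p,q=O(t)$, the sum in (8) is $(q-p)h(S_i)+o(t)$.

Consider the pseudometric $D(z,u)=\max_{j>i}\rho_j(z^j,u^j)/r_j$, with $D=0$ if $i=k$. Then $\kappa_q^i(B_D(\zeta,c))=M_{i+1}(q,c)$. Conditionally on $\mathcal F_q$, apply (5) with $m=\kappa_q^i|_A$ and $m'=\kappa_q^i$. This gives
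$$\mathbb E\left[\mathbf 1_A(\zeta)\,\frac{M_{i+1}(q,c)}{\kappa_q^i(A\cap B_D(\zeta,2c))}\right]\le1 .$$
By Markov's inequality, Borel–Cantelli and the density bound on $A$, almost surely for all large $t$,
$$M_{i+1}(q,c)\le t^2\kappa_q^i(A\cap B_D(\zeta,2c))\le t^2\Lambda_i\,\kappa_p^i(A\cap B_D(\zeta,2c)).$$
When $\zeta\in A$, every $z\in A$ satisfies $\rho_i(z^i,\xi^i)<r_i$. Hence $A\cap B_D(\zeta,2c)\subset\prod_{j\ge i}B(\xi^j,2cr_j)$. This proves the claim. ∎

Apply (11) for $i=k,k-1,\dots,1$ with $c=2^{k-i}$. Almost surely for all large $t$,
$$1\le t^{2k}\Lambda_1\cdots\Lambda_k\ \nu^\eta\Big(\prod_iB(\xi^i,2^ke^{-a_it})\Big).$$
We have $\frac1t\log(\Lambda_1\cdots\Lambda_k)\to\Delta+\theta h([k])+k\theta$. The factor $2^k$ in the radii is absorbed by a bounded shift of $t$. Letting $\theta\to0$ along a sequence shows that the upper limit in (1) is at most $\Delta$. This proves Theorems A and B. ∎

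## 6. Proof of Theorem C

Let $F_2=\langle a,b\rangle$ act on its Cayley tree. Write $z|_n$ for the prefix of length $n$ of a reduced word $z$, and $[w]$ for the cylinder of infinite reduced words beginning with $w$. We must find the lower and upper limits of
$$Q_n=-\tfrac1n\log\nu[\xi|_n].$$

**Construction.** Let $(p_j)_{j\ge0}$ be the probability vector proportional to $2^{-j^2}$. We take $\mu=\sum_jp_j\mu_j$. An increment is sampled by first choosing its *type* $j$ with probability $p_j$, and then sampling from $\mu_j$.

Let $\mu_0$ be any symmetric, fully supported probability measure. For $j\ge1$, let $\tau_j$ be the first time that an increment has type at least $j$, and put $u_j=w_{\tau_j-1}$. The law of $u_j$ depends only on $(p_i)$ and $\mu_0,\dots,\mu_{j-1}$. So we may inductively choose an integer $M_j\ge j$ with $\mathbb P(|u_j|>M_j)<1/j$, put $L_j=jM_j$, and take

* $\mu_j$ uniform on $\{a^{2L_j},a^{-2L_j}\}$ if $j$ is odd;
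* $\mu_j$ uniform on the reduced words of length $2L_j$ if $j$ is even.

The measure $\mu$ is symmetric and fully supported. Its harmonic measure is non-atomic [K00], so $\max_{|w|=n}\nu[w]\to0$.

Write $\xi=u_jg_j\xi'_j$, where $g_j=x_{\tau_j}$ and $\xi'_j=\xi\circ T^{\tau_j}$. The element $u_j$, the increment $g_j$ together with its type, and the point $\xi'_j$ are independent. The point $\xi'_j$ has law $\nu$.

Let $E_j$ be the event that $g_j$ has type exactly $j$, that $|u_j|\le M_j$, and that $(g_j^{-1}|\xi'_j)\le M_j$. Since $p_j/\sum_{i\ge j}p_i\to1$, we have $\mathbb P(E_j)\to1$. On $E_j$, at most $M_j$ letters cancel at either end of $g_j$. Hence, for $j\ge2$,
$$\xi|_{L_j}=(u_jg_j)|_{L_j}\quad\text{on }E_j .$$

**Odd $j$.** On $E_j$ this prefix takes at most $4\cdot3^{M_j}$ values. Thus
$$\mathbb P\big(E_j,\ \nu[\xi|_{L_j}]<9^{-M_j}\big)\le4\cdot3^{-M_j}.$$
So $Q_{L_j}\le(\log9)/j$ with probability tending to $1$.

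**Even $j$.** For fixed $u$ with $|u|\le M_j$, the prefix $(ug)|_{L_j}$ determines $g|_{L_j-M_j}$. Therefore $\mathbb P(E_j,\ \xi|_{L_j}=w)\le3^{-(L_j-M_j)}$ for every $w$. At most $3^{L_j-2M_j}$ words of length $L_j$ have $\nu[w]\ge3^{-(L_j-2M_j)}$. Thus
$$\mathbb P\big(E_j,\ \nu[\xi|_{L_j}]\ge3^{-(L_j-2M_j)}\big)\le3^{-M_j}.$$
So $Q_{L_j}\ge(1-2/j)\log3$ with probability tending to $1$.

Pass to odd and even subsequences along which the failure probabilities are summable. Then almost surely $\liminf Q_n=0$ and $\limsup Q_n\ge\log3$. Finally, $\mathbb P(\nu[\xi|_n]<n^{-2}3^{-n})\le\frac43n^{-2}$, so $\limsup Q_n\le\log3$ almost surely. ∎

By Theorem A, this example necessarily has $h=\ell=\infty$.

## 7. Proof of Theorem D

We use two standard facts.

* By Coornaert [Co], $\lambda(B(z,r))\asymp r^v$ for $0<r\le1$, and $\#\{g\in\Gamma:|g|\le r\}=O(e^{vr})$.
* By Kaimanovich [K00], $\nu$ is non-atomic and is the unique $\mu$-stationary probability measure on $\partial X$.

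By (2), the class of $\lambda$ is $\Gamma$-invariant. So the absolutely continuous and singular parts of $\nu$ are both stationary. By uniqueness, either $\nu\ll\lambda$ or $\nu\perp\lambda$. In both cases $\dim\nu=h/\ell$ by Theorem A.

### Good times

Since $|w_n|\to\infty$, the probability $p$ that the walk never returns to the identity is positive. The sets $\{z:(x|z)>R\}$ have diameter $O(e^{-R})$, uniformly in $x\in X$. As $\nu$ is non-atomic and $\partial X$ is compact, we can fix $R$ so that all these sets have $\nu$-measure at most $p/4$.

Write $\xi_k=\xi\circ T^k=w_k^{-1}\xi$. Call a time $k\ge1$ *good* if
$$w_{k'}\ne w_k\ \text{ for all }k'>k,\qquad(w_k^{-1}o|\xi_k)\le R,\qquad|w_k|<2\ell k .$$
The variables $w_k$ and $\xi_k$ are independent, and $|w_k|/k\to\ell$. So every sufficiently large $k$ is good with probability at least $p/2$.

Distinct good times give distinct elements $w_k$. Since $(w_ko|\xi)+(w_k^{-1}o|\xi_k)=|w_k|+O(\delta)$, every good time satisfies
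$$(w_ko|\xi)\ge|w_k|-R-O(\delta).\tag{12}$$

### The absolutely continuous case

If $\nu\ll\lambda$, every set of full $\nu$-measure has positive $\lambda$-measure. So $\dim\nu=v$.

Suppose also that the semigroup generated by the support of $\mu$ is a group $\Gamma'$. Then stationarity makes the class of $\nu$ invariant under $\Gamma'$. So $E=\{d\nu/d\lambda=0\}$ is $\Gamma'$-invariant modulo $\lambda$-null sets. We show that $\lambda(E)=0$ by Sullivan's classical argument at a conical density point.

The measure $\lambda$ is doubling, so $\xi$ is almost surely a $\lambda$-density point of the complement of $E$ [He, Theorem 1.8]. With positive probability there are infinitely many good times. Fix a path with both properties. For a large constant $M$ let $B_k=B(\xi,Me^{-|w_k|})$. By (2) and the density property,
$$\lambda(w_k^{-1}(E\cap B_k))\le C^ve^{v|w_k|}\lambda(E\cap B_k)\longrightarrow0 .$$

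If $k$ is good and $z\notin B_k$, then (12) and hyperbolicity give $(z|w_ko)\le|w_k|-\log M+O(1)$. Equivalently, $(w_k^{-1}z|w_k^{-1}o)\ge\log M-O(1)$. So $w_k^{-1}(\partial X\setminus B_k)$ has diameter $O(1/M)$, and hence $\lambda$-measure $O(M^{-v})$. Along good times we get
$$\lambda(E)=\lambda(w_k^{-1}E)\le o(1)+O(M^{-v}).$$
Thus $\lambda(E)=0$, and $\nu$ is equivalent to $\lambda$.

### The singular case

Assume that $\nu\perp\lambda$. We show that $h/\ell<v$.

**Step 1: coding rays.** By cocompactness there is $C_0$ such that for every $z\in\partial X$ and every integer $j\ge0$, some $\gamma_j(z)\in\Gamma$ satisfies
$$\big||\gamma_j(z)|-j\big|\le C_0,\qquad(\gamma_j(z)o|z)\ge j-C_0 .$$
Choose the first such element in a fixed enumeration of $\Gamma$. This choice is Borel in $z$. Write $\gamma_j=\gamma_j(\xi)$.

Hyperbolicity gives $(\gamma_jo|\gamma_{j+n}o)\ge j-C_0-\delta$. Hence, with $C_1=4C_0+2\delta$,
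$$|\gamma_j^{-1}\gamma_{j+n}|\le n+C_1,\qquad(\gamma_j^{-1}\gamma_{j+n}o\,|\,\gamma_j^{-1}\xi)\ge(\gamma_{j+n}o|\xi)-|\gamma_j|\ge n-C_1.\tag{13}$$
In the same way, for $g,g'\in\Gamma$, $z\in\partial X$ and $s\ge0$,
$$|g|,|g'|\le j+s\ \text{ and }\ (go|z),(g'o|z)\ge j-s\quad\Longrightarrow\quad|g^{-1}g'|\le4s+2\delta.\tag{14}$$

**Step 2: a null set is visited with positive frequency.** We find $c>0$ and a compact set $K$ with $\lambda(K)=0$ such that
$$\sum_{j=0}^{N-1}\mathbb P(\gamma_j^{-1}\xi\in K)\ge cN\qquad\text{for all large }N.\tag{15}$$

By (12), (14) and properness, there is a finite set $F\subset\Gamma$ such that $\gamma_j^{-1}w_k\in F$ whenever $k$ is good and $j=\lfloor|w_k|\rfloor$. Put
$$\mathcal J_N=\{\lfloor|w_k|\rfloor:\ k\text{ good},\ k\le N/(2\ell)\}\subset\{0,\dots,N-1\}.$$
Each $j$ arises from at most $\#F$ good times. So $\mathbb E\,\#\mathcal J_N\ge2cN$ for large $N$, where $c=p/(10\ell\,\#F)$.

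The finite measure $m=\sum_{f\in F}f\nu$ is singular to $\lambda$. Choose a compact set $K$ with $\lambda(K)=0$ and $m(\partial X\setminus K)\le2\ell c$. If $j\in\mathcal J_N$ arises from $k$, then $\gamma_j^{-1}\xi=f\xi_k$ for some $f\in F$. Each $\xi_k$ has law $\nu$, so
$$\mathbb E\,\#\{j\in\mathcal J_N:\gamma_j^{-1}\xi\notin K\}\le\sum_{1\le k\le N/(2\ell)}\ \sum_{f\in F}\mathbb P(f\xi_k\notin K)\le cN .$$
This proves (15).

**Step 3: few group elements point towards $K$.** Let
$$V_n=\{g:|g|\le n+C_1\},\qquad A_n=\{g\in V_n:(go|z)\ge n-C_1\text{ for some }z\in K\}.$$
Take a maximal $e^{-n}$-separated subset $K_n$ of $K$. The balls of radius $e^{-n}/2$ around its points are disjoint and lie in the $e^{-n}$-neighbourhood of $K$. The measure of that neighbourhood tends to $\lambda(K)=0$. Hence $\#K_n=o(e^{vn})$.

Every $g\in A_n$ satisfies $(go|z')\ge n-O(1)$ for some $z'\in K_n$. By (14) and properness, each $z'$ accounts for boundedly many $g$. So there are a constant $C_2$ and numbers $\epsilon_n\in(0,1]$ tending to $0$ with
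$$\#V_n\le C_2e^{vn},\qquad\#A_n\le\epsilon_nC_2e^{vn}.$$

**Step 4: an entropy gap.** Fix $n\ge1$ with $\log(2C_2)+c\log\epsilon_n\le-1$, and put $g_j=\gamma_j^{-1}\gamma_{j+n}$. By (13), we always have $g_j\in V_n$, and $g_j\in A_n$ whenever $\gamma_j^{-1}\xi\in K$. Conditioning on whether $g_j\in A_n$ gives
$$H(g_j)\le\log2+\log(C_2e^{vn})+\mathbb P(\gamma_j^{-1}\xi\in K)\log\epsilon_n .$$
By (15), $\sum_{j<N}H(g_j)\le N(vn-1)$ for all large $N$.

Take $N$ to be a large multiple of $n$. For some residue $i\in\{0,\dots,n-1\}$, the sum of $H(g_j)$ over $j<N$ with $j\equiv i\pmod n$ is at most $N(v-1/n)$. Now
$$\gamma_{i+N}=\gamma_i\,g_i\,g_{i+n}\cdots g_{i+N-n}\qquad\text{and}\qquad\gamma_i\in V_n .$$
So $H(\gamma_{i+N})\le\log\#V_n+N(v-1/n)$. Consequently
$$\liminf_{j\to\infty}H(\gamma_j)/j\le v-1/n .$$

On the other hand, $\{z:\gamma_j(z)=\gamma_j(\xi)\}\subset B(\xi,C_3e^{-j})$ for a constant $C_3$. Hence
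$$H(\gamma_j)\ge\mathbb E\big[-\log\nu(B(\xi,C_3e^{-j}))\big].$$
Theorem A and Fatou's lemma give $\liminf H(\gamma_j)/j\ge h/\ell$. Therefore $h/\ell\le v-1/n<v$. ∎

**Remark.** The last assertion of Theorem D fails for general semigroups. In $F_2$, take a uniformly random infinite reduced word beginning with $a$, and cut it before every occurrence of the letter $a$. The blocks are independent and identically distributed. Their law is non-elementary and has an exponential moment. Its harmonic measure is $\lambda$ conditioned on the cylinder $[a]$, which is absolutely continuous but not equivalent to $\lambda$.

## References

* [BHM] S. Blachère, P. Haïssinsky, P. Mathieu, *Harmonic measures versus quasiconformal measures for hyperbolic groups*, Ann. Sci. Éc. Norm. Supér. 44 (2011).
* [Bo] R. Bowen, *Some systems with unique equilibrium states*, Math. Systems Theory 8 (1974).
* [BL] A. Brown, H. Lee, *Exact dimensionality of hyperbolic stationary measures*, arXiv:2611.41830.
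* [BRH] A. Brown, F. Rodriguez Hertz, *Entropy formula for Furstenberg entropy: invariance principle and exact dimensionality of contracting stationary measures*, arXiv:2611.41798.
* [CFFT] K. Chawla, B. Forghani, J. Frisch, G. Tiozzo, *The Poisson boundary of hyperbolic groups without moment conditions*, arXiv:2209.02114.
* [Co] M. Coornaert, *Mesures de Patterson–Sullivan sur le bord d'un espace hyperbolique au sens de Gromov*, Pacific J. Math. 159 (1993).
* [DSU] T. Das, D. Simmons, M. Urbański, *Geometry and Dynamics in Gromov Hyperbolic Metric Spaces*, AMS, 2017.
* [DY] M. Dussaule, W. Yang, *The Hausdorff dimension of the harmonic measure for relatively hyperbolic groups*, arXiv:2010.07671.
* [FH] D.-J. Feng, H. Hu, *Dimension theory of iterated function systems*, Comm. Pure Appl. Math. 62 (2009).
* [Go] S. Gouëzel, *Exponential bounds for random walks on hyperbolic spaces without moment conditions*, Tunisian J. Math. 4 (2022); arXiv:2102.01408.
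* [GMM] S. Gouëzel, F. Mathéus, F. Maucourant, *Entropy and drift in word hyperbolic groups*, Invent. Math. 211 (2018).
* [Gr] R. M. Gray, *Entropy and Information Theory*, 2nd ed., Springer, 2011.
* [HJX] W. He, Y. Jiao, D. Xu, *Dimension theory of group actions by circle diffeomorphisms I: Stationary measures*, arXiv:2610.13254.
* [He] J. Heinonen, *Lectures on Analysis on Metric Spaces*, Springer, 2001.
* [HS] M. Hochman, B. Solomyak, *On the dimension of Furstenberg measure for $SL_2(\mathbb R)$ random matrix products*, Invent. Math. 210 (2017).
* [K98] V. Kaimanovich, *Hausdorff dimension of the harmonic measure on trees*, Ergodic Theory Dynam. Systems 18 (1998).
* [K00] V. Kaimanovich, *The Poisson formula for groups with hyperbolic properties*, Ann. of Math. 152 (2000).
* [KV] V. Kaimanovich, A. Vershik, *Random walks on discrete groups: boundary and entropy*, Ann. Probab. 11 (1983).
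* [L01] F. Ledrappier, *Some asymptotic properties of random walks on free groups*, CRM Proc. Lecture Notes 28 (2001).
* [LL] F. Ledrappier, P. Lessa, *Exact dimension of Furstenberg measures*, Geom. Funct. Anal. 33 (2023).
* [LY] F. Ledrappier, L.-S. Young, *The metric entropy of diffeomorphisms II*, Ann. of Math. 122 (1985).
* [LP] V. Le Prince, *Dimensional properties of the harmonic measure for a random walk on a hyperbolic group*, Trans. Amer. Math. Soc. 359 (2007).
* [Mu] S. Mukherjee, *Exact dimensionality of stationary measures for random diffeomorphisms with all Lyapunov exponents equal and negative*, arXiv:2609.10538.
* [Ra] A. Rapaport, *Exact dimensionality and Ledrappier–Young formula for the Furstenberg measure*, arXiv:2007.06326.
* [T19] R. Tanaka, *Dimension of harmonic measures in hyperbolic spaces*, Ergodic Theory Dynam. Systems 39 (2019); arXiv:1605.03874.
* [T24] R. Tanaka, *Dimension conservation of harmonic measures in products of hyperbolic spaces*, arXiv:2403.01661.
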